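# Power laws for all gaps of the critical almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly for which irrational frequencies all spectral gaps of the critical almost Mathieu operator obey a power-law lower bound in the gap label. This happens if and only if the partial quotients have bounded arithmetic means. The same condition characterizes Hölder continuity of the integrated density of states. In particular, the spectrum has positive Hausdorff dimension for every frequency of bounded type, including the golden mean. For almost every frequency, in contrast, the density of states measure has dimension zero. The proofs rest on two exact laws for the maximum of the Lyapunov exponent in a gap: it is monotone in the gap label, and it satisfies a reciprocity law under $\alpha\mapsto1/\alpha$.

## 1. Introduction

Consider on $\ell^2(\mathbb Z)$ the operator
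$$(H_{\alpha,\theta}u)_n=u_{n+1}+u_{n-1}-2\cos 2\pi(\theta+n\alpha)\,u_n .$$
The sign of the cosine is immaterial. For irrational $\alpha$, let $\Sigma=\Sigma_\alpha$ be the spectrum, $N$ the integrated density of states, $\mu=dN$, and $L$ the Lyapunov exponent.

For $k\ne0$, the gap with label $k$ is the interior $G_k$ of $\{E:N(E)=\{k\alpha\}\}$. The two unbounded components of $\mathbb R\setminus\Sigma$ have label $0$. For $\alpha=[a_1,a_2,\dots]\in(0,1)$ with convergents $p_n/q_n$, put
$$S_n=a_1+\dots+a_n .$$
Throughout, $c,C$ denote positive absolute constants.

### Previous results

Choi, Elliott and Yui [CEY] proved that the open gaps at frequency $p/q$ have length at least $8^{-q}$. Avila and Jitomirskaya [AJ] improved this to $e^{-\varepsilon q}$ for $p/q$ near a fixed irrational. Krasovsky [K] asked whether such exponential bounds can be improved, at least for some gaps. Under a parity condition on the $a_j$, he obtained power laws for the central gaps at rational frequencies, and hence for a sparse sequence of gaps at very well approximable irrationals. Helffer and Sjöstrand [HS] analysed the spectrum when all $a_j$ are large.

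That every $G_k$ is nonempty is the critical case of the Dry Ten Martini Problem. It was settled in 2026 by Borgnia and Faust [BF]; see also [BFL], and the work of Avila, You and Zhou announced in [GJY]. For noncritical coupling, gap opening is proved in [AYZ], and exponential bounds at Diophantine frequencies in [LYZZ]. To my knowledge, a power-law lower bound for all critical gaps was not known for any explicit frequency.

One has $\dim_H\Sigma_\alpha\le1/2$ for all irrational $\alpha$ [BJK]. Positive dimension was proved for a null set of frequencies in [HLQZ], and recently for almost every frequency by Qu and Wang [QW]. Both arguments require large partial quotients, so they do not cover the golden mean. Qu and Wang also expect $\mu$ to have positive Hausdorff dimension for almost every $\alpha$ [QW, Remark 1.2(ii)].

### New results

**Theorem A.** *For every irrational $\alpha\in(0,1)$ and every $n\ge1$:*

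1. *$|G_k|\ge e^{-CS_n}$ for all $0<|k|\le cq_n$.*
2. *$|G_{q_n}|\le Ce^{-cS_n}$.*
3. *Every interval of length at most $e^{-CS_n}$ has $\mu$-measure at most $C/q_n$.*
4. *Some interval of length at most $Ce^{-cS_n}$ has $\mu$-measure at least $1/(2q_n)$.*

**Theorem B.** *For irrational $\alpha\in(0,1)$, the following are equivalent:*

1. *$\Lambda:=\sup_nS_n/n<\infty$.*
2. *There is $\kappa$ such that $|G_k|\ge(2|k|)^{-\kappa}$ for all $k\neq0$.*
3. *$N$ is Hölder continuous.*

*In this case one can take $\kappa=C\Lambda$ and Hölder exponent $c/\Lambda$, and $\dim_H\Sigma_\alpha\ge c/\Lambda$.*

**Theorem C.** *For almost every $\alpha$,*
$$\lim_{\eta\to0}\frac{\log\mu([E-\eta,E+\eta])}{\log\eta}=0\qquad\text{for $\mu$-a.e. }E .$$

Thus $\mu$ is carried by a set of zero Hausdorff and packing dimension, contrary to the expectation in [QW]. Since $\mu$ is the phase average of the spectral measures, the same set carries the spectral measures of $H_{\alpha,\theta}$ for almost every $\theta$.

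**Theorem D.** *Let $p/q=[a_1,\dots,a_n]$ with $q\ge3$. Every band and every open gap of $\Sigma_{p/q}=\bigcup_\theta\operatorname{spec}H_{p/q,\theta}$ has length at least $e^{-CS_n}$. The lowest band has length at most $Ce^{-cS_n}$.*

One always has $S_n\le q$. For bounded partial quotients, the lower bound is a power of $q$.

These theorems follow from exact statements about the *gap heights*
$$h_k(\alpha)=\sup_{E\in G_k}L(E),\qquad h_k(\alpha)=0\ \text{ if }G_k=\emptyset .$$

**Theorem E.** *Let $\alpha>0$ be irrational and let $j,k\ge1$.*

1. *(Monotonicity.) $h_k(\alpha)\ge h_{k+1}(\alpha)$.*
2. *(Reciprocity.) $h_k(\alpha)\le\alpha\,h_j(1/\alpha)$ if $j<k\alpha$, and $h_k(\alpha)\ge\alpha\,h_j(1/\alpha)$ if $j>k\alpha$.*
3. *$h_k(\alpha)\ge c/k$.*

No earlier gap-opening theorem at irrational frequency is used. Sections 3–5 prove Theorem E, Section 6 converts heights into lengths, and Section 7 treats rational frequencies.

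## 2. Standard facts

General references are [DF, MJ].

**(F1)** The function $N$ is continuous, $\operatorname{supp}\mu=\Sigma\subset[-4,4]$, and $N(-E)=1-N(E)$. Hence $G_{-k}=-G_k$ and $h_{-k}=h_k$. The moments of $\mu$ are
$$\int E^m\,d\mu=\tau\big((U+U^{-1}+V+V^{-1})^m\big),$$
where $UV=e^{2\pi i\alpha}VU$ and $\tau$ extracts the constant term. The second moment is $4$ and the fourth is $28+8\cos2\pi\alpha$. The heights are unchanged under $\alpha\mapsto\alpha+1$ and $\alpha\mapsto-\alpha$.

**(F2)** The Thouless formula reads $L(z)=\int\log|z-E|\,d\mu(E)$. This function is continuous and nonnegative on $\mathbb C$, and vanishes exactly on $\Sigma$ [BJ]. In particular $h_k\le\log8$.

**(F3)** Put
$$A_E(x)=\begin{pmatrix}E+2\cos2\pi x&-1\\1&0\end{pmatrix}.$$
A real $E$ lies outside $\Sigma$ if and only if the cocycle $(\alpha,A_E)$ is uniformly hyperbolic.

The stable and unstable line fields of a uniformly hyperbolic analytic $SL(2,\mathbb R)$ cocycle are analytic. Being transverse, they have the same degree as maps $\mathbb R/\mathbb Z\to\mathbb{RP}^1$. We call this degree the *winding* of the cocycle.

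Measure angles in units of $\pi$. Let $\tilde A_E(x):\mathbb R\to\mathbb R$ lift the action of $A_E(x)$ on oriented directions, normalized by $\tilde A_E(x)(1/2)=1$. Its rotation number is $1-N(E)$. For $E\notin\Sigma$, let $\varphi$ be a continuous lift of the unstable line field. Then there are integers $d,m$ with
$$\varphi(x+1)=\varphi(x)+d,\qquad \tilde A_E(x)\varphi(x)=\varphi(x+\alpha)+m,\qquad 1-N(E)=d\alpha+m. \tag{1}$$
Thus $d=-k$ and $m=1+\lfloor k\alpha\rfloor$ on $G_k$, while $d=m=0$ for $E>4$.

## 3. Lowering the gap label

Write $w=e^{2\pi ix}$. We say that $M:\mathbb R/\mathbb Z\to SL(2,\mathbb R)$ is of *Harper type* if
$$M(x)=M_{-1}w^{-1}+M_0+M_1w,\qquad|\operatorname{tr}M_{-1}|=1 .$$

**Proposition 1.** *Let $M$ be of Harper type. Suppose that $(\alpha,M)$ is uniformly hyperbolic, with Lyapunov exponent $h$ and winding $d\neq0$. Then there is a real $E\notin\Sigma_\alpha$ with label $\pm(|d|-1)$ and $L(E)=h$.*

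The proof deforms $M$ by a factorization problem, as in the dressing method of integrable systems. A degree argument forces the factorization to degenerate, and an almost Mathieu cocycle appears wherever it does.

*Proof.* Let $g(x)$ be the real involution equal to $1$ on the unstable line and $-1$ on the stable line. It is analytic and traceless. Multiplication by $g$ commutes with the operator
$$(Tr)(x)=M(x-\alpha)r(x-\alpha).$$

**Step 1: spaces of sections.** We use Fourier series $\sum r_le^{2\pi ilx}$, $l\in\frac12\mathbb Z$, with finite norm $\sum(1+|l|)|r_l|$. For $t\in[0,\pi/2]$ and $\nu\in\frac12\mathbb Z$, let $X_t^\nu$ consist of the $\mathbb C^2$-valued $r$ with frequencies in $\nu+\mathbb Z$ such that

- $e^{-itg}r$ has only frequencies $\ge-\nu$;
- $e^{itg}r$ has only frequencies $\le\nu$.

These spaces are invariant under complex conjugation. Since $M$ and $M^{-1}=\operatorname{adj}M$ have degree one, $T^{\pm1}X^\nu_t\subset X_t^{\nu+1}$. Since $\det e^{itg}=1$,
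$$r\in X_t^\nu,\ r'\in X_t^{\nu'}\quad\Longrightarrow\quad\det(r,r')\text{ has only frequencies }|l|\le\nu+\nu'. \tag{2}$$

Birkhoff's factorization theorem [CG] gives
$$e^{2itg}=B_-\operatorname{diag}(w^n,w^{-n})B_+^{-1},\qquad n=n(t)\ge0,$$
with $B_+$ holomorphic and invertible on $|w|\le1$, and $B_-$ holomorphic and invertible on $1\le|w|\le\infty$. Consequently
$$X_t^\nu=\Big\{e^{itg}B_+\tbinom{v_1}{v_2}\Big\}, \tag{3}$$
where $v_1$ has frequencies $-\nu\le l\le\nu-n$ and $v_2$ has frequencies $-\nu\le l\le\nu+n$.

**Step 2: degenerate times.** Suppose $n\ge1$. By (3), $X_t^{-n/2}$ is spanned by one nowhere vanishing function $e$, which we may take real. Moreover
$$e_+:=e^{-itg}e=w^{n/2}b(w),$$
with $b$ holomorphic and nowhere zero on $|w|\le1$. The coefficients of $w^{n/2-1}$ in $Te_+$ and $T^{-1}e_+$ are, respectively,
$$e^{\pi i(2-n)\alpha}M_{-1}b(0)\qquad\text{and}\qquad e^{\pi in\alpha}(\operatorname{adj}M_{-1})\,b(0). \tag{4}$$

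We claim that $\Delta=\det(e,Te)$ is not identically zero. Otherwise $Te=\chi e$ with $\chi$ real, periodic and nowhere zero. Then $Te_+=\chi e_+$, so $\chi$ extends meromorphically to the disc, with no zeros or poles except possibly at $0$. Its winding number on the circle is zero, so it has no zero or pole at $0$ either. Hence both vectors in (4) vanish. This is impossible, because $M_{-1}+\operatorname{adj}M_{-1}=(\operatorname{tr}M_{-1})I$ is invertible.

By (2), it follows that $n=1$ and that $\Delta$ is a nonzero constant. Then also $\det(T^{-1}e,e)=\Delta$, so
$$Te+T^{-1}e=Pe,\qquad P=\det(T^{-1}e,Te)/\Delta .$$
By (2), $P$ is a real trigonometric polynomial of degree at most one. By (4), its coefficient of $w^{-1}$ is $e^{\pi i\alpha}\operatorname{tr}M_{-1}$. So $P(x)=E+2\cos2\pi(x+x_0)$ for some real $E,x_0$.

The antiperiodic matrix $B=(e,-T^{-1}e)$ has determinant $\Delta$ and satisfies
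$$M(x)B(x)=B(x+\alpha)A_E(x+\alpha+x_0).$$
Therefore
$$E\notin\Sigma_\alpha,\qquad L(E)=h,\qquad E\text{ has label }\pm(d-\deg e), \tag{5}$$
where $\deg e$ is the degree of the line field spanned by $e$.

**Step 3: a degree argument.** We now know that $n(t)\in\{0,1\}$. Define an integer $D(t)$ as follows.

If $n(t)=0$, the nonzero real elements of $X^0_t$ vanish nowhere and form a punctured plane. Their line fields therefore have a common degree $D(t)$, which is even.

If $n(t)=1$, then $X_t^0=\{(a\cos\pi x+a'\sin\pi x)e\}$. We put $D(t)=\deg e$, which is odd because $e$ is antiperiodic.

In both cases, each nonzero real element of $X_t^0$ lies in a continuous line field of degree $D(t)$.

The space $X_t^0$ is the kernel of the operator
$$r\mapsto(\Pi_{<0}e^{-itg}r,\ \Pi_{>0}e^{itg}r)$$
on periodic functions, where $\Pi$ denotes Fourier projection. This operator is norm-continuous in $t$. By the factorization and $n\le1$, it maps onto the product of the ranges of the two projections. Hence each real $r_{t_0}\in X_{t_0}^0$ extends, for $t$ near $t_0$, to a family of real $r_t\in X_t^0$ that is continuous in $C^1$.

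If $n(t_0)=0$, this shows that $D$ is constant near $t_0$. If $n(t_0)=1$, take $r_{t_0}=(\sin\pi x)e$. For nearby $t$, the function $\langle r_t,e\rangle$ has exactly one zero modulo $1$. So the line field of $r_t$ is perpendicular to $e$ at no more than one point, and $|D(t)-D(t_0)|\le1$.

It follows that $D$ takes every integer value between $D(0)$ and $D(\pi/2)$. Indeed, if $j$ is omitted, both $\{D<j\}$ and $\{D>j\}$ are open.

Finally, $X_0^0=\mathbb C^2$ and $X^0_{\pi/2}=g\,\mathbb C^2$. The involution $g$ is homotopic to the orthogonal reflection in the unstable line. Thus $D(0)=0$ and $D(\pi/2)=2d$. Choose $t$ with $D(t)=\operatorname{sgn}d$. This value is odd, so $n(t)=1$, and (5) completes the proof. ∎

Taking $M=A_E$ with $E\in G_{k+1}$ proves **Theorem E(1)**.

## 4. Reciprocity

Buslaev and Fedotov [BuF] discovered that Harper's equation has monodromy matrices that are trigonometric polynomials of degree one. We need such a matrix with continuous dependence on $E$ throughout $(-4,\infty)$, and we need its winding. We therefore give a direct construction. It uses the positive quadratic form of a difference operator of the kind studied in [LST].

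**Proposition 2.** *Let $\alpha>0$ and $E>-4$. There is an entire $SL(2,\mathbb C)$-valued function $\Psi_E$, real on $\mathbb R$ and jointly continuous in $(E,z)$, such that*
$$\Psi_E(z+\alpha)=A_E(z)\Psi_E(z),\qquad\Psi_E(0)=I,$$
*and such that $M_E(z)=\Psi_E(\alpha z+1)^{-1}\Psi_E(\alpha z)$ is a $1$-periodic trigonometric polynomial of degree at most one.*

*Proof.* Put $P(z)=E+2\cos2\pi z$ and
$$\omega(x)=2\pi|x|/\alpha-\pi+\pi/\alpha .$$
Let $\mathcal S$ be the space of entire solutions of
$$\psi(z+\alpha)+\psi(z-\alpha)=P(z)\psi(z) \tag{6}$$
that grow at most exponentially in each vertical strip and satisfy
$$e^{-\omega(x)|y|}\psi(x+iy)\in L^2(dy)\qquad\text{for every real }x. \tag{7}$$

**Step 1: Wronskians.** Write $W(\psi,\phi)(z)=\psi(z)\phi(z-\alpha)-\psi(z-\alpha)\phi(z)$. For $\psi,\phi\in\mathcal S$, both $W(\psi,\phi)$ and $W(\psi(\cdot+1),\phi)$ are entire, $\alpha$-periodic and exponentially bounded. They are therefore Laurent polynomials in $e^{2\pi iz/\alpha}$.

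On the line $x=\alpha/2$, the first belongs to $e^{2\pi|y|/\alpha}L^1$, so it is constant. On the line $x=(\alpha-1)/2$, the second belongs to $e^{4\pi|y|/\alpha}L^1$, because $2\omega(\frac{1+\alpha}2)=4\pi/\alpha$. So it has degree at most one.

**Step 2: construction of solutions.** Let $\mathcal H$ consist of the $f$ in the Hardy space $H^2(|\operatorname{Re}z|<\alpha/2)$ for which $e^{\pi|y|}f(iy)\in L^2$. Put
$$\|f\|_E^2=\int\Big(|f(\tfrac\alpha2+iy)|^2+|f(-\tfrac\alpha2+iy)|^2+(E+2\cosh2\pi y)|f(iy)|^2\Big)dy .$$
By Plancherel's theorem, the first two terms contribute at least $2\int|f(iy)|^2dy$. So for $E>-4$ these are equivalent Hilbert norms.

Fix $\xi\in i\mathbb R$ and let $K=K_\xi\in\mathcal H$ be the reproducing kernel at $\xi$. It depends continuously on $E$. Testing against $\overline{f(-\bar z)}$ gives, for all $f\in\mathcal H$,
$$\int\Big(K(iy+\tfrac\alpha2)f(iy-\tfrac\alpha2)+K(iy-\tfrac\alpha2)f(iy+\tfrac\alpha2)+(PKf)(iy)\Big)dy=f(\xi). \tag{8}$$

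Let $\gamma(z)=e^{z^2}/z$. For $F=K$ or $F=PK$, define
$$\mathcal C_\pm F(\zeta)=\int F(a+iy)\,\gamma(a+iy-\zeta)\,dy,$$
using any $a\in[-\alpha/2,\alpha/2]$ with $\pm(\operatorname{Re}\zeta-a)>0$. By Cauchy's theorem, $\mathcal C_\pm F$ is well defined and holomorphic for $\pm\operatorname{Re}\zeta>-\alpha/2$, and $\mathcal C_-F-\mathcal C_+F=2\pi F$ on the common strip. Both functions are $O(e^{2\pi|\operatorname{Im}\zeta|})$, locally uniformly in $\operatorname{Re}\zeta$.

Taking $f=\gamma(\cdot-\zeta)$ in (8) gives
$$\mathcal C_\pm K(\zeta+\alpha)+\mathcal C_\pm K(\zeta-\alpha)+\mathcal C_\pm(PK)(\zeta)=\gamma(\xi-\zeta),\qquad\pm\operatorname{Re}\zeta>\alpha/2 .$$
This identity continues $\mathcal C_\pm K$ meromorphically to $\pm\operatorname{Re}\zeta>-3\alpha/2$, with exactly one pole, a simple one at $\xi\mp\alpha$. So $K$ continues to $|\operatorname{Re}z|<3\alpha/2$, with simple poles exactly at $\xi\pm\alpha$. Subtracting the two continued identities gives
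$$K(z+\alpha)+K(z-\alpha)+P(z)K(z)=0,\qquad|\operatorname{Re}z|<\alpha/2.$$

Hence
$$\psi_\xi(z)=\sin\big(\pi(z-\xi)/\alpha\big)K_\xi(z)$$
is holomorphic on $|\operatorname{Re}z|<3\alpha/2$ and solves (6). That equation extends it to an entire function of at most exponential growth in vertical strips. The formulas above show that it is jointly continuous in $(E,z)$. Also $\psi_\xi(\xi)=0$ and $\psi_\xi(\xi-\alpha)\ne0$.

Since $K\in\mathcal H$, condition (7) holds for $x=0$ and $x=\pm\alpha/2$. Equation (6) propagates it to $x\in\alpha/2+\alpha\mathbb Z$. Between consecutive points of $\{0\}\cup(\alpha/2+\alpha\mathbb Z)$, the function $\omega$ is affine, say $\omega=Q'$ with $Q$ a real quadratic. For small $\varepsilon>0$, the function $\exp(Q(z)\tan\varepsilon z)$ is holomorphic on the corresponding strip, and its modulus is comparable to $e^{-\omega(x)|y|}$. The $L^2$ three-lines theorem, applied to its product with $\psi_\xi$, gives (7) for all $x$. Thus $\psi_\xi\in\mathcal S$.

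**Step 3: normalization.** For small $\xi\neq0$,
$$W(\psi_0,\psi_\xi)=\psi_0(-\alpha)\sin(\pi\xi/\alpha)\,\overline{K_0(\xi)}\ne0,$$
because $K_0(0)>0$. The same $\xi$ works for nearby $E$.

Form the matrix with columns $(\psi(z),\psi(z-\alpha))^T$ for $\psi=\psi_0,\psi_\xi$. Multiply it on the right by the inverse of its value at $0$, and call the result $\Psi_E$. By Step 1, $\det\Psi_E=1$, and $\Psi_E$ is the only matrix solution built from $\mathcal S$ that equals $I$ at $0$. It is therefore independent of $\xi$ and continuous in $E$. It is real on $\mathbb R$ because $\mathcal S$ is invariant under $\psi\mapsto\overline{\psi(\bar z)}$. The entries of $M_E(z/\alpha)$ are Wronskians of the second kind considered in Step 1. ∎

**Proposition 3.** *Let $\alpha>0$ be irrational and $E\in G_k$. Then $M_E$ is of Harper type. The cocycle $(1/\alpha,M_E)$ is uniformly hyperbolic, with exponent $L(E)/\alpha$ and winding $-(1+\lfloor k\alpha\rfloor)$.*

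*Proof.* First take any $E>-4$ outside $\Sigma$, and drop the subscript $E$. Denote cocycle iterates by superscripts. With $l=\lfloor n/\alpha\rfloor$,
$$M^{(n)}(z/\alpha)=\Psi(z+n)^{-1}\Psi(z)=\Psi(z+n-l\alpha)^{-1}A^{(-l)}(z)\Psi(z). \tag{9}$$
For $z$ in a compact set, the outer factors on the right are bounded uniformly in $n\in\mathbb Z$. So the exponent of $M$ on $\operatorname{Im}z=y$ is $1/\alpha$ times the exponent of $A$ on $\operatorname{Im}z=\alpha y$.

As $y\to+\infty$, $wM$ tends uniformly to the singular matrix $M_{-1}$. Its exponent therefore tends to $\log|\operatorname{tr}M_{-1}|$: use an invariant cone if the trace is nonzero, and $M_{-1}^2=0$ otherwise. In the same way, the exponent of $wA$ tends to $0$. Comparing the two gives $|\operatorname{tr}M_{-1}|=1$.

By (9), $\Psi^{-1}$ carries the unstable and stable lines of $A$ to stable and unstable lines of $M$. So $M$ is uniformly hyperbolic.

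To compute the winding, lift the action of $\Psi(x)$ on oriented directions to $\tilde\Psi(x)$, with $\tilde\Psi(0)=\mathrm{id}$. Since $\Psi(\alpha)=A(0)$, we have $\tilde\Psi(\alpha)=\tilde A(0)+r$ for an even integer $r$. By continuity, $r$ is independent of $E\in(-4,\infty)$. By (1), the winding of $M$ is
$$\tilde\Psi(\alpha)^{-1}\varphi(\alpha)-\varphi(0)=-m-r .$$

For $E>4$ we have $m=0$. If $r\ne0$, then $|r|\ge2$, and Proposition 1 gives
$$L(E)/\alpha\le h_{|r|-1}(1/\alpha)\le\log8$$
for all $E>4$. This is false for large $E$. Hence $r=0$. ∎

**Proof of Theorem E(2).** Let $1\le j<k\alpha$ and $E\in G_k$. Propositions 3 and 1, followed by monotonicity, give
$$L(E)/\alpha\le h_{\lfloor k\alpha\rfloor}(1/\alpha)\le h_j(1/\alpha).$$
This proves the first inequality. The second is the first with $(\alpha,j,k)$ replaced by $(1/\alpha,k,j)$. ∎

## 5. The size of the heights

We prove two elementary estimates, and then use reciprocity to carry them to all scales. Put $\delta=1/256$.

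**Lemma 4.** *Let $\alpha>0$ be irrational. Then $h_j(\alpha)\ge c$ if $(j-1)\alpha<\delta$ or if $j\le8$.*

*Proof.* Choose $b$ with $N(b)=1-\delta$. By (F1),
$$20\le\int E^4d\mu\le4b^2+2\delta\cdot4^4,$$
so $b^2\ge9/2$. The logarithmic potential of the arcsine measure on $[-b,b]$ is everywhere at least $\log(b/2)$. By (F2), the average of $L$ against that measure is therefore at least $\frac12\log\frac98$.

If $(j-1)\alpha<\delta$, every gap meeting $[-b,b]$ has label $|k|\ge j$. By monotonicity, $L\le h_j$ on $[-b,b]$. This proves the first case, which includes $j=1$ for every $\alpha$.

For $2\le j\le8$ we may assume $\alpha<1/2$. Either $j\alpha<\delta$, or reciprocity gives $h_j(\alpha)\ge(\delta/j)\,h_{\lceil j/2\rceil}(1/\alpha)$. Induction on $j$ completes the proof. ∎

**Lemma 5.** *Let $\alpha\in(0,1)$ be irrational. If $j\ge\max(1,\frac1{2\alpha}-6)$, then $h_j(\alpha)\le C\alpha$.*

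*Proof.* We use the chiral gauge, as in [K, BJK]. Write $U+V=(1+VU^{-1})U$ in (F1). The pair $U,VU^{-1}$ satisfies the same commutation relation as $U,V$. Hence $\mu$ is also the density of states measure of
$$(Ju)_n=b(\theta+n\alpha)u_{n+1}+b(\theta+(n-1)\alpha)u_{n-1},\qquad b(\theta)=2|\sin\pi\theta| .$$
Since $\int\log b=0$, the Thouless formula for Jacobi matrices [MJ] identifies $L(E)$ with the exponent of the cocycle $\operatorname{diag}(b^{-1},b)R_E$, where $R_v=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$.

Let $\eta=|E|+\alpha$ and $\kappa=(b^2+\eta^2)^{1/2}$. Conjugating by $\operatorname{diag}(\kappa^{1/2},\kappa^{-1/2})(\theta-\alpha/2)$ turns this cocycle into $\operatorname{diag}(r^{-1},r)R_v$, where
$$r(\theta)=\frac{b(\theta)}{\sqrt{\kappa(\theta-\alpha/2)\kappa(\theta+\alpha/2)}},\qquad v(\theta)=\frac E{\kappa(\theta-\alpha/2)} .$$
We have $|v|\le1$, and $R_v$ preserves the uniformly positive form $x^2-vxy+y^2$. Measuring vectors with these forms gives
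$$L(E)\le C\int|\log r|\,d\theta+C\int|v(\theta+\alpha)-v(\theta)|\,d\theta .$$
The second integral is at most $\alpha\operatorname{Var}v\le2\alpha$. Since $|(\log\kappa)''|\le C\kappa^{-2}$, the first is at most
$$\int\log(\kappa/b)+C\alpha^2\int\kappa^{-2}\le C\eta+C\alpha^2/\eta .$$
Thus
$$L(E)\le C(|E|+\alpha). \tag{10}$$

Next, for an integer $\ell\ge2$, consider $u_n=i^n\sin(\pi n/\ell)\mathbf 1_{[0,\ell]}(n)$ and its translates by $2\ell\mathbb Z$. Each satisfies $\|Ju\|\le\varepsilon\|u\|$ with $\varepsilon=C(\alpha+1/\ell)$. These vectors have disjoint supports, and so do their images under $J$. The min–max principle gives $\mu([-\varepsilon,\varepsilon])\ge1/(2\ell)$. Since $\ell$ is arbitrary and $\mu$ is symmetric,
$$|E|\le C\big(\alpha+|N(E)-\tfrac12|\big)\qquad(|E|\le4).$$
Together with (10), this gives $h_k\le C(\alpha+|\{k\alpha\}-\frac12|)$. Take $k=\max(1,\lceil\frac1{2\alpha}\rceil-6)$ and use monotonicity. ∎

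From now on $\alpha\in(0,1)$. Let $\alpha_n=[a_{n+1},a_{n+2},\dots]$, $\beta_{-1}=1$, and $\beta_n=\alpha_0\cdots\alpha_n=|q_n\alpha-p_n|$. We use the standard relations
$$q_{n+1}\beta_n+q_n\beta_{n+1}=1,\qquad\tfrac12<q_n\beta_{n-1}\le1,\qquad\alpha_n\alpha_{n+1}<\tfrac12,\qquad q_{n+2}\ge2q_n,$$
and $\operatorname{dist}(k\alpha,\mathbb Z)\ge\beta_{n-1}$ for $0<|k|<q_n$. Put $c_0=\delta/2$.

**Proposition 6.** *There are absolute constants $c_1,C_1>0$ such that, for all $n\ge0$ and $k\ge1$,*
$$h_k\le C_1/q_n\quad\text{if }k\ge q_n/2, \tag{11}$$
$$h_k\ge c_1/q_n\quad\text{if }k\le c_0q_{n+1}. \tag{12}$$
*Moreover $h_k\ge c/k$, which is Theorem E(3).*

*Proof.* Apply reciprocity $m$ times, always rounding the label down, or always rounding it up. The total rounding error is less than $1+\alpha_{m-1}+\alpha_{m-1}\alpha_{m-2}+\dots<4$. With monotonicity, this gives
$$h_k(\alpha)\le\beta_{m-1}h_j(\alpha_m)\quad\text{if }1\le j\le k\beta_{m-1}-4, \tag{13}$$
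$$h_k(\alpha)\ge\beta_{m-1}h_j(\alpha_m)\quad\text{if }j\ge k\beta_{m-1}+4. \tag{14}$$

Suppose $k\beta_n\le c_0$, and put $j=\lceil k\beta_{n-1}\rceil+4$. Either $j\le8$, or $(j-1)\alpha_n<2k\beta_n\le\delta$. So (14) and Lemma 4 give $h_k\ge c\beta_{n-1}$. This proves (12). Taking the least $n\ge0$ with $k\beta_n\le c_0$ gives $h_k\ge c/k$.

For (11) we may assume $q_n\ge10$. Let $m$ be the largest index with $q_n\beta_{m-1}\ge10$. Then $0\le m<n$, $\beta_m<10/q_n$, and $k\beta_{m-1}\ge5$. Also
$$k\beta_{m-1}\ge\frac{q_{m+1}\beta_{m-1}}2=\frac{1-q_m\beta_{m+1}}{2\alpha_m}\ge\frac1{2\alpha_m}-\frac12 .$$
So Lemma 5 applies to $\alpha_m$ with $j=\lfloor k\beta_{m-1}\rfloor-4$. By (13), $h_k\le C\beta_{m-1}\alpha_m=C\beta_m\le C/q_n$. ∎

## 6. From heights to lengths

Call a gap *$n$-large* if its label satisfies $|k|<q_n/2$. This includes the two unbounded gaps. An *$n$-cluster* is a component of the complement in $\mathbb R$ of the $n$-large gaps. All gaps are open by Theorem E(3), and every $n$-cluster $I$ satisfies
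$$\frac1{2q_n}<\beta_{n-1}\le\mu(I)\le\frac4{q_n},\qquad\max_IL\le\frac{C_1}{q_n}. \tag{15}$$
The last inequality is (11). For the upper bound on $\mu(I)$, note that the points $k\alpha$ with $|k|<q_n/2$ are within $1/q_n$ of the points $kp_n/q_n$. Modulo $1$, the latter omit at most one multiple of $1/q_n$.

For $E\in\Sigma$, define
$$f_E(\eta)=L(E+i\eta)=\frac12\int\log\Big(1+\frac{\eta^2}{(E-E')^2}\Big)d\mu(E') .$$
This is an increasing homeomorphism of $[0,\infty)$. We have
$$\mu([E-\eta,E+\eta])\le3f_E(\eta),\qquad\max_{|z-E|\le\eta}L(z)\le Cf_E(\eta). \tag{16}$$
The second bound follows from Harnack's inequality and the monotonicity of $L(x+iy)$ in $|y|$.

### Lower bounds for lengths

**Proposition 7.** *If $n\ge1$ and $\operatorname{dist}(z,\Sigma)\le e^{-CS_n}$, then $L(z)\le C/q_n$.*

*Proof.* Fix $E\in\Sigma$ and write $f=f_E$. We claim that, for an absolute $\varepsilon\in(0,1/2)$,
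$$f(\eta)\ge4C_1/q_j\quad\Longrightarrow\quad f(\varepsilon\eta)\le f(\eta)-c/q_j. \tag{17}$$

If $\mu([E-\eta,E+\eta])\ge1/(2q_j)$, the integral formula gives
$$f(\eta)-f(\varepsilon\eta)\ge\frac1{4q_j}\log\frac2{1+\varepsilon^2}.$$

Otherwise, by (15), the interval $[E-\eta,E+\eta]$ meets at most one $j$-large gap. So $L\le C_1/q_j$ on one of its two halves. Slit the disc $|z-E|<\eta$ along that half. Seen from $E+i\varepsilon\eta$, the circle has harmonic measure at most $C\sqrt\varepsilon$ in the slit disc. Subharmonicity and (16) give
$$f(\varepsilon\eta)\le C_1/q_j+C\sqrt\varepsilon\, f(\eta)\le f(\eta)/2$$
when $\varepsilon$ is small. This proves (17).

We may assume that $f(1)\le\log9\le4C_1$. By (17), lowering $f$ from at most $4C_1/q_{j-1}$ to at most $4C_1/q_j$ takes at most $Cq_j/q_{j-1}\le Ca_j$ multiplications of $\eta$ by $\varepsilon$. Hence $f(e^{-CS_n})\le4C_1/q_n$. Now apply (16). ∎

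**Proof of Theorem A(1) and A(3).** If $|k|\le cq_n$ with $c$ small, then by Theorem E(3) the height $h_k$ exceeds the bound in Proposition 7. So $G_k$ contains a point at distance more than $e^{-CS_n}$ from $\Sigma$. This proves (1). Part (3) follows from Proposition 7 and (16). ∎

### Upper bounds for lengths

Let $a_*\ge4/c_0$ be a large absolute constant, fixed below. Say that $E\in\Sigma$ is *$j$-trapped* if $a_{j+1}\ge a_*$ and one of the following holds:

- $E=\min\Sigma$;
- $N(E)$ lies strictly between the values of $N$ on two gaps whose labels are at most $c_0q_{j+1}$ in modulus, and these two values differ by $\beta_j$.

**Proposition 8.** *The $n$-cluster $I_n(E)$ containing $E\in\Sigma$ satisfies*
$$|I_n(E)|\le C\exp\Big(-cn-c\sum_{\substack{0\le j<n\\E\text{ is $j$-trapped}}}a_{j+1}\Big).$$

*Proof.* We use the comb map of Marchenko and Ostrovskii [MO],
$$\Phi(z)=\pi+i\int\log(z-E')\,d\mu(E'),\qquad z\in\mathbb C_+ .$$
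It has $\operatorname{Im}\Phi=L>0$ and $0<\operatorname{Re}\Phi<\pi$, and it extends continuously to $\mathbb R$ as $\pi N+iL$.

Since $\operatorname{Re}\Phi'>0$, integration along segments shows that $\Phi$ is univalent on $\mathbb C_+$ and that $\Omega=\Phi(\mathbb C_+)$ is disjoint from $\Phi(\mathbb R)$. Thus $\Omega$ omits the slits $\pi\{k\alpha\}+i[0,h_k]$. Koebe's theorem gives
$$\eta f_E'(\eta)\le4\operatorname{dist}(\Phi(E+i\eta),\partial\Omega).$$
Writing $\rho=f_E^{-1}$, we obtain in particular
$$(\log\rho)'(y)\ge1/(4y)\qquad(y>0). \tag{18}$$

Suppose $E$ is $j$-trapped. By (12), the curve $\eta\mapsto\Phi(E+i\eta)$ starts between two vertical walls, which are $\pi\beta_j$ apart and have height at least $c_1/q_j$. For $E=\min\Sigma$, these are the imaginary axis and the slit over $\pi\beta_j$, whose label is $\pm q_j$. The curve cannot cross the walls, so
$$(\log\rho)'(y)\ge\frac1{4\pi\beta_j}\ge\frac{q_{j+1}}{4\pi}\qquad(0<y<c_1/q_j). \tag{19}$$

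Next we compare $I=I_n(E)$ with $\rho$. The function
$$u(z)=-\operatorname{Im}\big(\Phi(z)-\Phi(E)+i/q_n\big)^{-1}$$
is positive and harmonic on $\mathbb C_+$, and $u\le1/L$. By (15), $u\ge cq_n$ on $I$. Seen from $E+i|I|$, the interval $I$ has harmonic measure at least $1/4$. Hence $f_E(|I|)\le C_2/q_n$ for an absolute $C_2>c_1$. Equivalently,
$$|I|\le\rho(C_2/q_n).$$

Fix $a_*\ge2C_2/c_1$. We estimate the integral of $(\log\rho)'$ over $[C_2/q_n,C_2]$ in two ways. By (18), it is at least $\frac14\log q_n\ge cn-C$. By (19), each trapped $j<n$ contributes at least $ca_{j+1}$ on the interval $[C_2/q_{j+1},c_1/q_j]$, and these intervals are disjoint. Finally, $\rho(C_2)\le e^{C_2}$ because $f_E(\eta)\ge\log\eta$. Averaging the two estimates proves the proposition. ∎

**Proof of Theorem A(2) and A(4).** The point $E=\min\Sigma$ is $j$-trapped whenever $a_{j+1}\ge a_*$. So $|I_n(E)|\le Ce^{-cS_n}$. By (15), this interval has measure at least $\beta_{n-1}>1/(2q_n)$, which proves (4). It contains the gap on which $N=\beta_n$, and that gap has label $\pm q_n$. This proves (2). ∎

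**Proof of Theorem B.** Suppose $S_n\le\Lambda n$ for all $n$. The least $n$ with $|k|\le cq_n$ satisfies $n\le C\log(2|k|)$. So A(1) gives $|G_k|\ge(2|k|)^{-C\Lambda}$.

By A(3), intervals of length $e^{-C\Lambda n}$ have measure at most $C2^{-n/2}$. Hence $N$ is Hölder continuous with exponent $c/\Lambda$. The mass distribution principle gives $\dim_H\Sigma\ge c/\Lambda$.

Conversely, condition (2) together with A(2) gives $S_n=O(1+\log q_n)$. So does condition (3) together with A(4). By concavity,
$$\log q_n\le\sum_{j\le n}\log(1+a_j)\le n\log(1+S_n/n).$$
Therefore $S_n/n$ is bounded. ∎

**Proof of Theorem C.** Define sets $Y_j\subset\mathbb R/\mathbb Z$ as follows. If $a_{j+1}<a_*$, put $Y_j=\emptyset$. Otherwise put $\ell=\lfloor c_0a_{j+1}\rfloor-1$, and let $Y_j$ be the union, over $0\le k<q_j$, of the arcs of length $\ell\beta_j$ from $k\alpha$ to $(k+\ell q_j)\alpha$.

These arcs are disjoint, because $\ell\beta_j<\beta_{j-1}$. Hence $|Y_j|\ge c$ when $a_{j+1}\ge a_*$. The points $(k+iq_j)\alpha$, $0\le i\le\ell$, cut the arcs into pieces of length $\beta_j$, and their labels are at most $c_0q_{j+1}$. So $E\in\Sigma$ is $j$-trapped whenever $N(E)\in Y_j\setminus\alpha\mathbb Z$.

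The $q_j$ arcs of a nonempty $Y_j$ have equal length at most $1/q_j$, and they start within $1/q_j$ of distinct multiples of $1/q_j$. So $|Y_j\cap J|=|Y_j||J|+O(1/q_j)$ for every arc $J$. Consequently, for $i<j$,
$$\big||Y_i\cap Y_j|-|Y_i||Y_j|\big|\le Cq_i/q_j\le C2^{-(j-i)/2}.$$

Fix an integer $R$ and put $t_j=\min(a_{j+1},R)$. Then $\sum_{j<n}t_j\mathbf 1_{Y_j}$ has variance $O(n)$. Chebyshev's inequality and the Borel–Cantelli lemma along the squares give
$$\sum_{j<n}t_j\big(\mathbf 1_{Y_j}(x)-|Y_j|\big)=o(n)\qquad\text{for a.e. }x .$$
For almost every $\alpha$, the ergodic theorem for the Gauss map gives
$$\liminf_{n\to\infty}\frac1n\sum_{j<n}t_j|Y_j|\ge c\log R-C$$
for every $R$. Hence $\frac1n\sum_{j<n}a_{j+1}\mathbf 1_{Y_j}(x)\to\infty$ for almost every $x$.

The map $N$ sends $\mu$ to Lebesgue measure. Proposition 8 therefore gives
$$\tfrac1n\log|I_n(E)|\to-\infty\qquad\text{for $\mu$-a.e. }E.$$
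On the other hand, for almost every $\alpha$, Lévy's theorem gives $\mu(I_n(E))\ge1/(2q_n)\ge e^{-2n}$ for large $n$. Thus, for every $R$,
$$\mu([E-e^{-Rn},E+e^{-Rn}])\ge e^{-2n}\qquad\text{for all large }n.$$
The upper local dimension of $\mu$ at $E$ is then at most $2/R$, and $R$ is arbitrary. ∎

## 7. Rational frequencies: proof of Theorem D

Let $\zeta=e^{2\pi ip/q}$. Let $u,v$ be $q\times q$ unitaries with $uv=\zeta vu$, $u^q=e^{is}$ and $v^q=e^{it}$, and put $\mathsf H=u+u^*+v+v^*$. Chambers' formula reads
$$\det(E-\mathsf H)=\sigma(E)-2\cos s-2\cos t,$$
where $\sigma$ is monic of degree $q$ and has the parity of $q$. The set $\Sigma_{p/q}=\sigma^{-1}[-4,4]$ consists of $q$ bands, each mapped onto $[-4,4]$. For even $q$, the two central bands meet at $0$. See [CEY, K].

**Bands.** Let $\alpha\to p/q$ through irrationals whose expansions begin with $a_1,\dots,a_n$. By convergence of moments, $\mu$ converges weakly to the $(s,t)$-average of the eigenvalue distributions of $\mathsf H$. This limit has support $\Sigma_{p/q}$ and gives each band mass $1/q$.

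The lowest $n$-cluster has length at most $Ce^{-cS_n}$ and mass at least $\beta_{n-1}\to1/q$. In the limit, this gives the upper bound for the lowest band.

Let $\varepsilon=e^{-CS_n}$ be as in Proposition 7. For nonreal $z$ with $\operatorname{dist}(z,\Sigma_{p/q})<\varepsilon$, that proposition gives in the limit
$$\frac1{4\pi^2q}\int_0^{2\pi}\!\!\int_0^{2\pi}\log|\sigma(z)-2\cos s-2\cos t|\,ds\,dt\le\frac Cq .$$
Hence $|\sigma|\le C$ on the complex $\varepsilon$-neighbourhood of $\Sigma_{p/q}$. By Cauchy's estimates,
$$|\sigma'|\le C\varepsilon^{-1},\qquad|\sigma''|\le C\varepsilon^{-2} \tag{20}$$
within distance $\varepsilon/2$ of $\Sigma_{p/q}$. So every band has length at least $c\varepsilon$.

**Gaps.** Let $E_*$ be an endpoint of an open gap. We bound $\sigma'(E_*)$ from below by the Gaussian binomial argument of [CEY]. Choose $u^q=v^q=\pm1$ so that $\mathsf H$ has characteristic polynomial $\sigma-\sigma(E_*)$. Put
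$$F(x)=\frac{\sigma(x)-\sigma(E_*)}{x-E_*}\quad(q\text{ odd}),\qquad F(x)=\frac{\sigma(x)-\sigma(E_*)}{x^2-E_*^2}\quad(q\text{ even}).$$
In the even case $|E_*|\ge c\varepsilon$, by the band estimate. In both cases $F$ is monic of degree $2m$, where $m=\lfloor(q-1)/2\rfloor$.

The only words contributing to $\operatorname{tr}(F(\mathsf H)v^{-m}u^{-m})$ consist of $m$ letters $u$ and $m$ letters $v$. The noncommutative binomial theorem therefore gives
$$\|F(\mathsf H)\|\ge\frac1q\big|\operatorname{tr}(F(\mathsf H)v^{-m}u^{-m})\big|=\prod_{i=1}^m\frac{|1-\zeta^{m+i}|}{|1-\zeta^i|}\ge1 .$$
Indeed, the product equals $1$ for odd $q$ and $2/|1-\zeta|$ for even $q$.

The polynomial $F$ vanishes at every eigenvalue of $\mathsf H$ other than $E_*$ and, in the even case, $-E_*$. In that case $F$ is even. So $|F(E_*)|\ge1$, and hence $|\sigma'(E_*)|\ge c\varepsilon$. Since $\sigma'$ has a zero in the gap, (20) shows that the gap has length at least $c\varepsilon^3$. ∎
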